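\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\Large \bf The optimal regularity for approximating Lyapunov exponents
of hyperbolic measures by periodic orbits}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We find the exact threshold, strictly below the H\"older classes, on the modulus of continuity of the derivative under which periodic orbits approximate the Lyapunov exponents of every hyperbolic ergodic measure. Beyond the threshold, and in particular in class $C^1$, the two-torus has minimal uniquely ergodic diffeomorphisms for which area is a hyperbolic measure.
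\end{abstract}
\bigskip

\section{Introduction}

Let $f$ be a $C^1$ diffeomorphism of a closed $d$-dimensional Riemannian manifold $M$, and let $m$ be an ergodic invariant probability measure. By the Oseledec theorem, the growth rates
$$\lim_{n\to\infty}\frac1n\log\|D_xf^nv\|,\qquad 0\ne v\in T_xM,$$
exist for almost every $x$ and do not depend on $x$. Listed with multiplicity, they are the Lyapunov exponents $\lambda_1\le\dots\le\lambda_d$ of $m$. The measure is hyperbolic if none of them vanishes. When $Df$ is H\"older continuous, Katok \cite{K} proved that hyperbolic periodic orbits accumulate on the support of a hyperbolic measure. Wang and Sun \cite{WS} proved that these orbits can be chosen with all their exponents close to those of $m$. We determine how much of the H\"older hypothesis this theorem needs.

For this purpose we let the H\"older exponent decay with the scale. An \emph{exponent function} is a nonincreasing function $\alpha:[1,\infty)\to(0,1]$ such that $t\alpha(t)$ is nondecreasing and unbounded. It defines a modulus $\omega$ by
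$$\omega(e^{-t})=e^{-t\alpha(t)}\quad(t\ge1),\qquad \omega(r)=\omega(1/e)\quad(r\ge1/e).$$
We say that $f$ is $C^{1+\alpha(\cdot)}$ if, in local charts, $\|D_xf-D_yf\|\le K\omega(d(x,y))$ for some constant $K$. Constant functions $\alpha$ give the H\"older classes, and only the values of $\alpha$ at large $t$ matter. The answer is expressed through the tower
$$\tau_0=1,\qquad \tau_{n+1}=e^{\tau_n}.$$

\begin{Thm}\label{main}
Let $\alpha$ be an exponent function and let $d\ge2$.

{\rm(a)} Suppose that $\sum_n\alpha(\tau_n)=\infty$. Let $f$ be a $C^{1+\alpha(\cdot)}$ diffeomorphism of a closed $d$-manifold, and let $m$ be a hyperbolic ergodic measure with exponents $\lambda_1\le\dots\le\lambda_d$. Then for every $\gamma>0$ there is a hyperbolic periodic point $z$ whose exponents $\lambda^z_1\le\dots\le\lambda^z_d$ satisfy $|\lambda_i-\lambda_i^z|<\gamma$ for all $i$.

{\rm(b)} Suppose that $\sum_n\alpha(\tau_n)<\infty$. Then some $C^{1+\alpha(\cdot)}$ diffeomorphism of a closed $d$-manifold has a hyperbolic ergodic measure and no periodic point. For $d=2$ it can be taken to be a minimal, uniquely ergodic, area-preserving diffeomorphism of $\T^2$, the hyperbolic measure being area.
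\end{Thm}

For example, let $\log^*$ be the piecewise linear function with $\log^*\tau_n=n$, and let $s>0$. For the modulus
$$\omega(r)=r^{1/(\log^*(1/r))^{s}}$$
the approximation theorem holds if and only if $s\le1$. It fails for $\omega(r)=r^{1/\log\log(1/r)}$. Hence both the theorem of Wang and Sun and Katok's closing lemma are false in the classes $C^1$ and $C^{1+\rm Dini}$.

In the H\"older setting the result of \cite{WS} has been extended to linear cocycles by Kalinin \cite{Ka} and Kalinin and Sadovskaya \cite{KS}, and to horseshoes by Avila, Crovisier and Wilkinson \cite{ACW}. We also obtain approximation by horseshoes under the hypothesis of (a); see Theorem \ref{pos}. Below H\"older regularity, the earlier results that we know for a given diffeomorphism assume something about the Oseledec splitting. It is dominated in the works of Zhou and Sun \cite{ZS}, Gelfert \cite{G} and Wang, Zou and Cao \cite{WZC}, and it extends continuously in the work of Cao, Mi and Zou \cite{CMZ}. Domination is also assumed in the $C^{1+\rm Dini}$ theory of Ding, Gan and Tong \cite{DGT}. Part (a) makes no such assumption, and part (b) shows that in $C^1$ some assumption is needed.

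In the negative direction, Pugh \cite{P} and Bonatti, Crovisier and Shinohara \cite{BCS} showed that the Pesin stable manifold theorem fails in $C^1$. The hyperbolic measures in the main theorem of \cite{BCS} are nevertheless limits of hyperbolic periodic orbits. Bochi \cite{B} showed that periodic approximation of exponents fails for continuous cocycles over a hyperbolic base. In part (b) the cocycle is the derivative itself and there are no periodic orbits at all. Our surface examples have zero entropy. Thus they also violate Pesin's entropy formula, but they do not decide whether a $C^1$ surface diffeomorphism of positive entropy must have a periodic point.

Section 2 collects the tools. Section 3 treats the divergent case, and Section 4 constructs the examples on $\T^2$. Theorem \ref{main} is deduced in Section 5.

\section{Preliminaries}

\subsection{The modulus}
The assumptions on $\alpha$ imply that $\omega(r)$ is nondecreasing, that $\omega(r)/r$ is nonincreasing, and that $\omega(r)\ge r$ for small $r$. So the class $C^{1+\alpha(\cdot)}$ does not depend on the charts. For $f$ in this class there is $K$ such that
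\begin{equation}\label{mod}
\|D_v(\exp_{fx}^{-1}\circ f\circ\exp_x)-D_xf\|\le K\omega(\|v\|)
\end{equation}
for all $x\in M$ and all $v\in T_xM$ in a ball of fixed small radius.

\subsection{Oseledec--Pesin reduction \cite{KM}}\label{red}
Let $\chi_1<\dots<\chi_s$ be the distinct exponents of $m$. Write $\R^d=V_1\oplus\dots\oplus V_s$, where $\dim V_i$ is the multiplicity of $\chi_i$, and let $|v|$ be the maximum of the Euclidean norms of the components of $v$. Given $\varepsilon>0$, call a linear map $A$ of $\R^d$ \emph{adapted} if it preserves each $V_i$ and
$$e^{\chi_i-\varepsilon}|v|\le|Av|\le e^{\chi_i+\varepsilon}|v|\qquad(v\in V_i).$$
The reduction theorem and the tempering lemma \cite[Section S.2]{KM} concern measurable cocycles, so they apply to any $C^1$ diffeomorphism. They give an invariant set $X$ of full measure, measurable linear isomorphisms $L_x:\R^d\to T_xM$ and a measurable function $\ell:X\to[0,\infty)$ such that $A_x=L_{fx}^{-1}\,D_xf\,L_x$ is adapted and
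\begin{equation}\label{temp}
\|L_x^{\pm1}\|\le e^{\ell(x)},\qquad |\ell(fx)-\ell(x)|\le1 .
\end{equation}
We put $\psi_x=\exp_x\circ L_x$.

\subsection{Maximal inequality and local entropy \cite{BK}}
For an integrable function $u\ge0$ and $t>0$, the maximal ergodic inequality reads
$$m\Big\{x:\ \sup_{k\ge1}\frac1k\sum_{i<k}u(f^ix)>t\Big\}\le\frac1t\int u\,dm .$$
Let $B_p(x,\rho)=\{y: d(f^kx,f^ky)<\rho,\ 0\le k<p\}$. If $h_m(f)>0$, the Brin--Katok theorem states that, for almost every $x$,
$$\lim_{\rho\to0}\liminf_{p\to\infty}-\frac1p\log m(B_p(x,\rho))=h_m(f).$$

\subsection{A criterion for hyperbolicity}
The following is the usual cone argument.

\begin{Lem}\label{cone}
Let $10\varepsilon$ be smaller than all $|\chi_i|$ and all $\chi_{i+1}-\chi_i$. There is $\eta_0>0$ with the following property. Let $\Lambda$ be a compact invariant set. Suppose that along each orbit $(z_k)$ in $\Lambda$ there are isomorphisms $D_k:\R^d\to T_{z_k}M$, with $\|D_k^{\pm1}\|$ bounded uniformly over $\Lambda$, such that each $B_k=D_{k+1}^{-1}\,D_{z_k}f\,D_k$ is within $\eta_0$ of an adapted map. Then $\Lambda$ is uniformly hyperbolic, and every ergodic measure $\nu$ on $\Lambda$ satisfies $|\lambda_j(\nu)-\lambda_j|\le2\varepsilon$ for all $j$.
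\end{Lem}

\begin{proof}
Fix $i$ and write $v=v'+v''$ with $v'\in\bigoplus_{j<i}V_j$ and $v''\in V''=\bigoplus_{j\ge i}V_j$. If $|v'|\le|v''|$, then $|v|=|v''|$ and
$$|(B_kv)''|\ge(e^{\chi_i-\varepsilon}-\eta_0)|v|,\qquad |(B_kv)'|\le(e^{\chi_{i-1}+\varepsilon}+\eta_0)|v|,$$
the second inequality being void for $i=1$. For small $\eta_0$ the cone $|v'|\le|v''|$ is therefore invariant and is expanded by at least $e^{\chi_i-2\varepsilon}$ at each step. So $D_0V''$ contains no nonzero vector of growth rate below $\chi_i-2\varepsilon$, and at least $\dim V''$ exponents of $\nu$ are $\ge\chi_i-2\varepsilon$. The same argument for the inverses shows that at least $\sum_{j\le i}\dim V_j$ exponents are $\le\chi_i+2\varepsilon$. This proves the estimate. The two cones that separate the positive $\chi_j$ from the negative ones give uniform hyperbolicity.
\end{proof}

\section{Periodic orbits and horseshoes in the divergent case}

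\begin{Thm}\label{pos}
Suppose that $\sum_n\alpha(\tau_n)=\infty$. Let $f$ be $C^{1+\alpha(\cdot)}$, let $m$ be a hyperbolic ergodic measure, let $\mathcal U$ be a weak$^*$ neighborhood of $m$, and let $\gamma>0$. Then, for some arbitrarily large $p$, there is a nonempty compact set $\Lambda_0$ such that:

{\rm(i)} $f^p|_{\Lambda_0}$ is conjugate to a full shift on at least $e^{p(h_m(f)-\gamma)}$ symbols;

{\rm(ii)} $\Lambda=\bigcup_kf^k\Lambda_0$ is uniformly hyperbolic and lies within $\gamma$ of $\supp m$;

{\rm(iii)} every ergodic measure $\nu$ on $\Lambda$ belongs to $\mathcal U$ and satisfies $|\lambda_i(\nu)-\lambda_i|<\gamma$ for all $i$.
\end{Thm}

We first describe the idea. An orbit returns to within $e^{-2T}$ of itself in a time exponential in $T$. It can be closed if, during that time, $\ell$ grows with a slope that is small compared with the H\"older exponent at the scales involved. These scales occupy a bounded number of floors of the tower. Since $\ell$ has bounded increments, the amounts by which it moves on the different floors are summable. If $\sum\alpha(\tau_n)$ diverges, there are floors where this amount is negligible compared with $\alpha$. On such a floor we follow Katok's scheme \cite{K,KM}. A tower of exponentials, together with a pigeonhole count of returns, also occurs in the finitary $C^2$ closing lemma of Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ}.

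\begin{Lem}\label{floor}
Suppose that $\sum_n\alpha(\tau_n)=\infty$. Let $0<c\le1$ and put $\alpha_n=\alpha(\tau_{n+2})$ and
$$G_n=\{x\in X:\ \ell(f^kx)\le c\,\alpha_n(\tau_n+|k|)\ \text{ for all }|k|\le\tau_{n+2}\}.$$
Then $m(G_n)\to1$ and $\alpha_n\tau_n\to\infty$ along a subsequence.
\end{Lem}

\begin{proof}
Let $\ell_n=\min\{\max\{\ell,\tau_{n-1}\},\tau_{n+3}\}$ and $b_n=\int|\ell_n\circ f-\ell_n|\,dm$. The integrand at $x$ is the length of the part of $[\tau_{n-1},\tau_{n+3}]$ that lies between $\ell(x)$ and $\ell(fx)$. Almost every real number belongs to at most four of these intervals, so $\sum b_n\le4$ by \eqref{temp}. Also $\sum\tau_{n-1}/\tau_n<\infty$. Since $\sum\alpha_n=\infty$, along a subsequence we have
$$\frac{b_n+\tau_{n-1}/\tau_n}{\alpha_n}\longrightarrow0 .$$
Along it $\alpha_n\tau_n\to\infty$, and eventually $\tau_{n-1}\le c\alpha_n\tau_n$.

By the maximal inequality for $f$ and $f^{-1}$, outside a set of measure at most $2b_n/(c\alpha_n)$ we have $|\ell_n(f^kx)-\ell_n(x)|\le c\alpha_n|k|$ for all $k\in\Z$. If in addition $\ell(x)\le\tau_{n-1}$, then for $|k|\le\tau_{n+2}$
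$$\ell_n(f^kx)\le c\alpha_n(\tau_n+|k|)\le2\tau_{n+2}<\tau_{n+3}.$$
The upper truncation is thus inactive, and $\ell(f^kx)\le\ell_n(f^kx)$. Hence $x\in G_n$. The measure of the excluded points tends to zero.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{pos}.}
Fix $\varepsilon<\gamma/2$ as in Lemma \ref{cone}, and take the objects of Section \ref{red}. Put
$$\chi=\min_i|\chi_i|,\qquad \sigma=\min\{1,\chi/2\},\qquad\theta=e^{-\chi+\varepsilon}.$$
Then $\theta e^\sigma<1$, and we fix $0<\eta\le\eta_0$ with $(\theta+2\eta)e^\sigma\le1$. Choose continuous functions $u_1,\dots,u_j$ and $\gamma'>0$ such that $\mathcal U$ contains every probability measure whose integrals of the $u_i$ are within $\gamma'$ of those of $m$.

The theorems of Lusin, Egorov, Birkhoff and Brin--Katok give $\rho>0$, $p_0$, and a compact set $P\subset X\cap\supp m$ with $m(P)>3/4$, with the following properties. The map $x\mapsto L_x$ is continuous on $P$. For $x\in P$ and $p\ge p_0$, the length $p$ Birkhoff averages of the $u_i$ at $x$ are within $\gamma'/3$ of their integrals, and
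\begin{equation}\label{bk}
m(B_p(x,\rho))\le e^{-p(h_m(f)-\gamma/2)}.
\end{equation}
(This last bound is trivial if $h_m(f)=0$.) Apply Lemma \ref{floor} with $c=\sigma/10$, take $n$ large in the subsequence, and write $T=\tau_n$.

\medskip
\noindent{\bf Step 1.} We find many orbit segments that return quickly.

Partition $M$ into $O(e^{2dT})$ Borel sets of diameter at most $e^{-2T}$. One of them meets $P\cap G_n$ in a set $Z$ with $m(Z)\ge e^{-3dT}$. Consider the sets $f^{-i\lceil T^2\rceil}Z$ for $0\le i<\lceil2/m(Z)\rceil$. Their measures add up to at least $2$, so the measures of their pairwise intersections add up to at least $1$. Hence there is $p$ with
$$T^2\le p\le e^{4dT}\le\tau_{n+2},\qquad m(Z\cap f^{-p}Z)\ge e^{-7dT}.$$
Let $W$ be a maximal subset of $Z\cap f^{-p}Z$ in which no point lies in the set $B_p(\cdot,\rho)$ of another. These sets cover $Z\cap f^{-p}Z$, so \eqref{bk} gives
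$$\#W\ge e^{-7dT}e^{p(h_m(f)-\gamma/2)}\ge e^{p(h_m(f)-\gamma)}.$$

\medskip
\noindent{\bf Step 2.} We show that $f$ is almost linear in charts along these segments.

Given $w=(w_i)\in W^\Z$, put, for $i\in\Z$ and $0\le k<p$,
$$x_{ip+k}=f^kw_i,\qquad s_{ip+k}=T+\sigma\min\{k,p-k\}.$$
For $k\in\Z$ let $r_k=e^{-s_k}$, $A_k=A_{x_k}$ and $F_k=\psi_{x_{k+1}}^{-1}\circ f\circ\psi_{x_k}$. Note that $r_{k\pm1}\le e^\sigma r_k$. We claim that
\begin{equation}\label{lin}
\|D_vF_k-A_k\|\le\eta\quad\text{for }|v|\le r_k,\qquad |F_k(0)|\le\eta r_k .
\end{equation}

Both $w_i$ and $f^pw_i$ belong to $G_n$, so $\ell(x_k)\le\alpha_ns_k/10$. Therefore $|v|\le r_k$ implies $\|L_{x_k}v\|\le e^{-0.9s_k}$. Since $s_k\le\tau_{n+2}$, we have $\alpha(0.9s_k)\ge\alpha_n$. By \eqref{mod} and \eqref{temp}, the map $\hat F_k=\psi_{fx_k}^{-1}\circ f\circ\psi_{x_k}$ satisfies $\hat F_k(0)=0$ and
$$\|D_v\hat F_k-A_k\|\le Ke^{2\ell(x_k)+1}e^{-0.9\alpha_ns_k}\le Ke^{1-0.7\alpha_nT}\qquad(|v|\le r_k).$$
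The right side tends to $0$ along the subsequence. This proves \eqref{lin} unless $p$ divides $k+1$.

In that remaining case $F_k=(\psi_{x_{k+1}}^{-1}\circ\psi_{fx_k})\circ\hat F_k$, where $fx_k$ and $x_{k+1}$ both lie in $Z\subset P$. On $P$ the maps $L_x^{\pm1}$ are bounded and uniformly continuous. So the transition map sends $0$ to a point of norm $O(e^{-2T})$, and its derivative tends to the identity uniformly on balls of radius $O(e^{-T})$. As $e^{-T-1}\le r_k\le e^{-T}$ here, \eqref{lin} holds in this case too.

\medskip
\noindent{\bf Step 3.} We shadow the sequences $(x_k)$.

Let the superscripts $-$ and $+$ denote the components in the sums of the $V_i$ with $\chi_i<0$ and $\chi_i>0$. Put $E_k=F_k-A_k$. On the ball $|v|\le r_k$ this map is $\eta$-Lipschitz and bounded by $2\eta r_k$. On the space of sequences $(v_k)$ with $|v_k|\le r_k$, with the supremum metric, define $\mathcal T$ by
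$$(\mathcal Tv)_k^-=F_{k-1}^-(v_{k-1}),\qquad (\mathcal Tv)_k^+=A_k^{-1}\big(v_{k+1}^+-E_k^+(v_k)\big).$$
Both components have norm at most $(\theta+2\eta)e^\sigma r_k\le r_k$, and $\mathcal T$ is a contraction with constant $\theta+\eta<1$. Its unique fixed point satisfies $v_{k+1}=F_k(v_k)$. So $\pi(w)=\psi_{x_0}(v_0)$ satisfies
\begin{equation}\label{shadow}
f^k\pi(w)=\psi_{x_k}(v_k),\qquad d(f^k\pi(w),x_k)\le e^{-0.9T}\qquad(k\in\Z).
\end{equation}

By uniqueness, $\pi$ intertwines the shift with $f^p$. It is continuous, because each iterate $(\mathcal T^i0)_0$ depends on finitely many symbols and these iterates converge uniformly in $w$. It is injective by \eqref{shadow} once $2e^{-0.9T}<\rho$. Thus $\Lambda_0=\pi(W^\Z)$ satisfies (i).

Only finitely many charts $\psi_{x_k}$ occur, so \eqref{lin} allows us to apply Lemma \ref{cone} with $D_k=D_{v_k}\psi_{x_k}$. This gives hyperbolicity and the estimate of the exponents. Finally, for large $T$, \eqref{shadow} and the choice of $P$ show that $\Lambda$ lies within $\gamma$ of $\supp m$, and that the average of each $u_i$ over each block of length $p$ is within $2\gamma'/3$ of $\int u_i\,dm$. Hence every ergodic measure on $\Lambda$ lies in $\mathcal U$. \qed

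\section{A hyperbolic measure without periodic orbits}

\begin{Thm}\label{neg}
Suppose that $\sum_n\alpha(\tau_n)<\infty$. Then there is an area-preserving $C^{1+\alpha(\cdot)}$ diffeomorphism $f$ of $\T^2$ which is minimal and uniquely ergodic, has zero topological entropy, and has Lyapunov exponents $\pm\lambda$ with $\lambda\ge1/2$ with respect to area.
\end{Thm}

We use the approximation by conjugation method of Anosov and Katok \cite{AK}. The map $f$ is a limit of periodic maps. For a map of period $q$ in the sequence, the derivative along a typical orbit grows exponentially in $q$ and then returns to the identity. Small shears of size $\delta$ at the two turning points destroy this cancellation, at a cost of $\log(1/\delta)$ each. We apply such shears during the first half of a new period $q'=e^{O(q)}$ and undo them, in reverse order, during the second half. The shears live at scale $e^{-O(q)}$, so the modulus $\omega$ allows $\delta\approx e^{-Cq\alpha(q)}$. The exponent then drops by about $C\alpha(q)$, and the successive periods grow like the tower. The averaging over a phase in Lemma \ref{local} is in the spirit of Herman's subharmonicity method \cite{H}.

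In this section all maps other than the limit $f$ are smooth and preserve area and orientation. Their derivatives lie in $SL(2,\R)$, where $\|A^{-1}\|=\|A\|\ge1$. Integrals are taken with respect to area. We write $R_a(x,y)=(x+a,y)$ and $[H]=\max\{\|DH\|_\infty,\|D^2H\|_\infty\}$. The chain rule gives
\begin{equation}\label{chain}
[H\circ G]\le2[H][G]^2,\qquad [H^{-1}]\le[H]^4 .
\end{equation}
It also shows that if every block of consecutive factors of $\Psi=\varphi_n\circ\dots\circ\varphi_1$ has derivative bounded by $K\ge1$, then
\begin{equation}\label{chain2}
\|D^2\Psi\|_\infty\le nK^3\max_l\|D^2\varphi_l\|_\infty .
\end{equation}

\begin{Lem}\label{local}
There is an absolute constant $C_0\ge1$ with the following property. Let $M_1,\dots,M_{n+1}\in SL(2,\R)$ have norms at most $B$, and put $\sigma_l=\|M_{l+1}M_l^{-1}\|$. Let $0<\delta\le1$ and $0<\varepsilon\le1/32$. Then there are diffeomorphisms $\varphi_1,\dots,\varphi_n$ with compact support in $Q=(0,1)^2$ such that
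\begin{equation}\label{small}
\|M_l\,D(\varphi_l^{\pm1})\,M_l^{-1}-I\|_\infty\le\delta,\qquad\|D^2(\varphi_l^{\pm1})\|_\infty\le C_0B^4/\varepsilon,
\end{equation}
and such that the maps $\Psi_l=\varphi_l\circ\dots\circ\varphi_1$, $\Psi_0=\mathrm{id}$, satisfy
\begin{equation}\label{grow}
\int_Q\log\|D\Psi_n\|\ge(1-16\varepsilon)\sum_{l=1}^n\log\sigma_l-n\log\frac{C_0}\delta-2\log B .
\end{equation}
\end{Lem}

\begin{proof}
Multiplying each $M_l$ on the left by a rotation does not change the statement. So we may assume that
\begin{equation}\label{svd}
|M_{l+1}v|\ge\sigma_l\,|(M_lv)_1|\qquad(v\in\R^2,\ l\le n),
\end{equation}
where $|\cdot|$ is now the Euclidean norm and the subscript denotes the first coordinate.

Let $\beta$ have compact support in $Q$, equal $1$ on $[\varepsilon,1-\varepsilon]^2$, and satisfy $\|D^j\beta\|_\infty=O(\varepsilon^{-j})$ for $0\le j\le3$. Put $\eta=\varepsilon/B$ and $\kappa=c\delta$, where $c<1$ is a small absolute constant. For $\xi\in[0,2\pi]$ consider the Hamiltonian
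$$U(w)=\kappa\eta^2\,\beta(M_l^{-1}w)\sin(w_2/\eta+\xi).$$
We have $\|D^jU\|_\infty=O(\kappa\eta^{2-j})$ for $j\le3$. By Gronwall's inequality, the time-one map $\theta$ of $\dot w=(\partial_2U,-\partial_1U)$ satisfies $\|D(\theta^{\pm1})-I\|_\infty\le\delta$ and $\|D^2(\theta^{\pm1})\|_\infty=O(1/\eta)$. Hence $\varphi_l=M_l^{-1}\circ\theta\circ M_l$ satisfies \eqref{small} for every $\xi$.

Let $z\in Q^0=(2\varepsilon,1-2\varepsilon)^2$ and $w=M_lz$. The trajectory of $w$ stays in the region where the cutoff equals $1$, since $B\kappa\eta<\varepsilon$. So
$$D_w\theta=\begin{pmatrix}1&-\kappa\sin(w_2/\eta+\xi)\\0&1\end{pmatrix}.$$
For real $v_1,v_2$, Jensen's formula for a quadratic polynomial in $e^{i\xi}$ gives
$$\frac1{2\pi}\int_0^{2\pi}\log|v_1-\kappa v_2\sin\xi|\,d\xi\ge\log\frac{\max\{|v_1|,\kappa|v_2|\}}2\ge\log\frac{\kappa|(v_1,v_2)|}3 .$$
By \eqref{svd}, for $v\ne0$ the mean over $\xi$ of $\log(|M_{l+1}D_z\varphi_lv|/|M_lv|)$ is at least $\log\sigma_l+\log(\kappa/3)$. For $z\in Q\setminus Q^0$, a set of area at most $8\varepsilon$, this logarithm is at least $-\log\sigma_l-\log2$ for every $\xi$.

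Now choose the phases one at a time. Put $Y_l=\int_Q\log|M_{l+1}\,D\Psi_l\,M_1^{-1}e_1|$, so that $Y_0=0$. Since $\Psi_{l-1}$ preserves area, the mean of $Y_l-Y_{l-1}$ over the phase of $\varphi_l$ is at least $(1-16\varepsilon)\log\sigma_l+\log(\kappa/3)$. Fix a phase for which this bound is met. Summing over $l$ gives \eqref{grow}.
\end{proof}

Put $B_0=(e^3C_0)^2$ and $\Gamma=\log(4B_0^2)$. Consider a pair $(a,H)$, where $a=p/q$ is in lowest terms, $q\ge2$, and $H$ is a diffeomorphism of $\T^2$. We call $q$ its order, and we define
$$F=H\circ R_a\circ H^{-1},\qquad \Delta(z)=\max_{0\le j<i<q}\log\big\|DH(R_a^iz)\,DH(R_a^jz)^{-1}\big\|,\qquad E=\frac1q\int\Delta .$$
The function $\Delta$ is $R_a$-invariant, and the matrix in its definition equals $DF^{i-j}(F^jHz)$. We call the pair a \emph{stage} if
$$[H]\le e^{7\Gamma q},\qquad \|DF\|_\infty\le e^\Gamma .$$
For a stage we have $0\le\Delta\le\Gamma q$ and $E\le\Gamma$.

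To a rational number $a$ with denominator $q$ we associate the squares
$$Q_{t,r}=\Big(ta-\frac1{2q},\,ta+\frac1{2q}\Big)\times\Big(\frac rq,\frac{r+1}q\Big),\qquad t,r\in\Z/q\Z .$$
They tile $\T^2$, and $R_aQ_{t,r}=Q_{t+1,r}$. We transplant diffeomorphisms with compact support in $Q$ to these squares by translation and rescaling. This preserves first derivatives and multiplies second derivatives by $q$. If $h$ acts on $Q_{t,r}$ as $h_{t,r}$, then
\begin{equation}\label{cob}
h\circ R_a\circ h^{-1}=\Phi\circ R_a,\quad\text{where $\Phi$ acts on $Q_{t,r}$ as }h_{t,r}\circ h_{t-1,r}^{-1}.
\end{equation}

\begin{Lem}\label{base}
For every large even $q$ there is a stage of order $q$ with $\|DF\|_\infty\le e^\Gamma/2$ and $E\ge1$.
\end{Lem}

\begin{proof}
Apply Lemma \ref{local} with $n=q/2$, $\delta=1$, $\varepsilon=1/32$, and with the $M_l$ alternating between $I$ and $\operatorname{diag}(B_0,B_0^{-1})$. Take $a=1/q$, and let $H$ act on $Q_{t,r}$ as $\Psi_{|t|}$ for $-n<t\le n$. By \eqref{small} and \eqref{cob}, $\|DF\|_\infty\le2B_0^2=e^\Gamma/2$. By \eqref{chain2}, $[H]=O(q^2e^{3\Gamma n})$, so $[H]\le e^{7\Gamma q}$. On $Q_{0,r}$ we have $\Delta\ge\log\|D\Psi_n\|$. Hence \eqref{grow} gives $\int\Delta\ge3n-2\log B_0\ge q$.
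\end{proof}

\begin{Lem}\label{step}
There is an absolute constant $C\ge1$ with the following property. Let $(a,H)$ be a stage of sufficiently large order $q$, and let $e^{-q}\le\delta\le1$. Then there is a pair $(a',H')$ of order $q'\ge e^q$, with associated $F'$ and $E'$, such that:

{\rm(a)} $d_{C^0}(F',F)\le e^{-3\Gamma q}$, \ $\|DF'-DF\|_\infty\le C\delta$, \ $[F]+[F']\le e^{Cq}$;

{\rm(b)} $[H']\le e^{7\Gamma q'}$;

{\rm(c)} $E'\ge E-\big(C+\log(1/\delta)\big)/q$;

{\rm(d)} the average of a Lipschitz function $u$ over any orbit of $F'$ differs from $\int u$ by at most $C(\|u\|_\infty+\Lip u)/q$.
\end{Lem}

\begin{proof}
The implied constants below are absolute, as is the lower bound on $q$. In particular they do not depend on $\delta$ or on the stage.

\medskip
\noindent{\bf Step 1.} We change the conjugacy without changing $F$.

Put $N=\lceil e^{15\Gamma q}\rceil$ and $J=N^2$. We have
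\begin{equation}\label{dist}
\|DH(z)DH(z')^{-1}-I\|\le e^{14\Gamma q}d(z,z'),\qquad\text{hence}\qquad\Lip\Delta\le2e^{14\Gamma q}.
\end{equation}
For $0\le j<J$, let $I_j$ be the closed interval of length $\mu=(1-1/q)/(2qJ)$ concentric with $[j/(2qJ),(j+1)/(2qJ)]$. Choose a smooth function $c:\R\to\R$ with
$$c(x+1/q)=c(x)+1/q,\qquad c=j/N\ \text{ on }I_j\cup(-I_j),$$
and with first and second derivatives bounded by $e^{O(q)}$. Define
$$g(x,y)=\Big(c(x)-Ny,\ y+\frac{x-c(x)}N\Big).$$
This is the shear $(x,y)\mapsto(x,y+(x-c(x))/N)$ followed by the shear $(x,y)\mapsto(x-Ny,y)$. So $g$ is a diffeomorphism of $\T^2$ that commutes with $R_{1/q}$. The map $G=H\circ g$ satisfies $F=G\circ R_a\circ G^{-1}$ and $[G^{\pm1}]\le e^{O(q)}$.

For $x\in\pm I_j$ we have
\begin{equation}\label{aff}
g(x,y)=z_j(y)+\Big(0,\frac xN\Big),\qquad Dg=S:=\begin{pmatrix}0&-N\\1/N&1\end{pmatrix},
\end{equation}
where $z_j(y)=(j/N-Ny,\ y-j/N^2)$. Writing $j=j_1+Nj_2$ with $0\le j_1,j_2<N$, we see that $z_j(y)$ is within $1/N$ of the grid point $z_0(y)+(j_1/N,-j_2/N)$. Thus, for every Lipschitz function $v$ and every $y$,
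\begin{equation}\label{equi}
\Big|\frac1J\sum_{j<J}v(z_j(y))-\int v\Big|\le\frac{2\Lip v}N .
\end{equation}

\medskip
\noindent{\bf Step 2.} We choose the new rotation and the perturbations.

Write $a=p/q$. Choose an integer $q'$ with $pq'\equiv-1\pmod q$ and
\begin{equation}\label{qq}
\max\{100\Gamma q^2J,\ e^{4\Gamma q}[G]^2\}\le q'\le e^{O(q)}.
\end{equation}
Then $a'=a+1/(qq')$ has denominator exactly $q'$. From now on $Q_{t,r}$ denotes the squares associated with $a'$, and we take $-q'/2<t\le q'/2$.

Let $T_j$ be the set of integers $t$ such that $t/(qq')\in I_j$ is at distance at least $1/q'$ from the endpoints of $I_j$. The sets $T_0,\dots,T_{J-1}$ are disjoint intervals of integers, in increasing order, contained in $[1,q'/2-q]$. Each has at least $qq'\mu-2q-1\ge(b+1)q$ elements, where $b=\lfloor q'\mu\rfloor-4$. By \eqref{qq}, the number $n=2bJ$ satisfies
\begin{equation}\label{count}
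(1-3/q)\,q'/q\le n-J<n\le q'/q .
\end{equation}
Put $z_{j,r}=z_j(r/q')$. Since $ta'=ta+t/(qq')$ and $g$ commutes with $R_a$, \eqref{aff} and \eqref{qq} give
\begin{equation}\label{near}
d\big(g(w),R_a^tz_{j,r}\big)\le1/N,\quad D_wg=S\qquad(t\in\pm T_j,\ w\in\overline{Q_{t,r}}).
\end{equation}

Fix a row $r$. For each $j$ take two distinct residues $i_1,i_2$ modulo $q$ that realize the maximum in $\Delta(z_{j,r})$. Choose $2b$ increasing elements of $T_j$ and $2b$ decreasing elements of $-T_j$, both with residues $i_1,i_2,i_1,i_2,\dots$. Listing these for $j=0,\dots,J-1$ gives times
$$t_n^*<\dots<t_1^*<0<t_1<\dots<t_n,\qquad t_l^*\equiv t_l\pmod q .$$
For $t_l\in T_j$ put $M_l=DH(R_a^{t_l}z_{j,r})\,S$, and put $M_{n+1}=M_n$. These matrices have norm at most some $B=e^{O(q)}$. If $t_l$ and $t_{l+1}$ both lie in $T_j$, then $\log\sigma_l=\Delta(z_{j,r})\le\Gamma q$. For the remaining $J$ values of $l$ we have $0\le\log\sigma_l\le14\Gamma q$. By \eqref{dist} and \eqref{near},
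\begin{equation}\label{frame}
\|D_wG\,M_l^{-1}\|\le2\qquad(w\in Q_{t_l,r}\cup Q_{t_l^*,r}).
\end{equation}

Apply Lemma \ref{local} to these matrices, with the given $\delta$ and with $\varepsilon=1/q$. Let $h$ act on $Q_{t,r}$ as $\Psi_{l(t)}$, where
$$l(t)=\#\{l:t_l\le t\}\quad(t\ge0),\qquad l(t)=\#\{l:t_l^*>t\}\quad(t\le0).$$
We have $l(t)=n$ at both ends of the range of $t$. So the map $\Phi$ of \eqref{cob} acts as $\varphi_l$ on $Q_{t_l,r}$, as $\varphi_l^{-1}$ on $Q_{t_l^*,r}$, and as the identity on the other squares of the row. Do this in every row, and put $H'=G\circ h$. Then
$$F'=G\circ\Phi\circ R_{a'}\circ G^{-1}.$$

\medskip
\noindent{\bf Step 3.} We verify (a)--(d).

(a) The map $\Phi$ moves points by at most $2/q'$. So $d_{C^0}(F',F)\le3[G]/q'\le e^{-3\Gamma q}$. For $z=G(w)$ and $w'=R_{a'}w$, the matrix $D_zF'(D_zF)^{-1}$ is the product of the three factors
$$D_{\Phi w'}G\,(D_{w'}G)^{-1},\qquad D_{w'}G\,D_{w'}\Phi\,(D_{w'}G)^{-1},\qquad D_{w'}G\,(D_{R_aw}G)^{-1}.$$
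The first and third are within $2[G]^2/q'\le\delta$ of $I$. The second is within $4\delta$ of $I$, by \eqref{small} and \eqref{frame}. Hence $\|DF'-DF\|_\infty=O(\delta)$. Finally $[\Phi]=O(B^4qq')\le e^{O(q)}$, so \eqref{chain} gives $[F]+[F']\le e^{O(q)}$.

(b) By \eqref{small}, \eqref{qq} and \eqref{count}, every block of consecutive factors of $\Psi_n$ has derivative bounded by
$$B^2\prod_{l=1}^n2\sigma_l\le B^2\,(2e^{\Gamma q})^{q'/q}\,e^{14\Gamma qJ}\le e^{2\Gamma q'}.$$
So $\|Dh\|_\infty\le e^{2\Gamma q'}$, and $\|D^2h\|_\infty\le e^{O(q)}e^{6\Gamma q'}$ by \eqref{chain2}. Since $q'\ge e^q$,
$$[H']\le[G]\big(\|Dh\|_\infty^2+\|D^2h\|_\infty\big)\le e^{7\Gamma q'}.$$

(c) The map $h$ is the identity on $Q_{0,r}$ and acts as $\Psi_n$ on $Q_{t_n,r}$. So the function $\Delta'$ of the new pair satisfies $\Delta'\ge\log\|D\Psi_n\|-2\log[G]$ on $Q_{0,r}$. By \eqref{grow}, its mean over $Q_{0,r}$ is at least
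$$(1-16/q)(2b-1)\sum_{j<J}\Delta(z_{j,r})-n\log(C_0/\delta)-O(q).$$
By \eqref{dist} and \eqref{equi}, $J^{-1}\sum_j\Delta(z_{j,r})\ge qE-1$. Using $(2b-1)J=n-J$, \eqref{count} and $E\le\Gamma$, we find that the mean is at least
$$q'\Big(E-\frac{O(1)+\log(1/\delta)}q\Big).$$
As $\Delta'$ is $R_{a'}$-invariant, $\int\Delta'$ is the average of these means over $r$.

(d) An orbit of $F'$ consists of points $G(w_t)$ with $w_t\in\overline{Q_{t,r}}$, one for each $t$, where $r$ is fixed. Select $bq$ consecutive times in each $T_j$ and in each $-T_j$. By \eqref{count} this omits a fraction at most $3/q$ of all times. Let $v=u\circ H$, so that $\int v=\int u$ and $\Lip v\le e^{7\Gamma q}\Lip u$. By \eqref{near}, the average of $u(G(w_t))$ over the selected times is within $\Lip v/N$ of
$$\frac1q\sum_{i<q}\frac1J\sum_{j<J}v(R_a^iz_{j,r}).$$
By \eqref{equi}, this is within $2\Lip v/N$ of $\int u$. This proves (d).
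\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{neg}.}
Start with a stage of large order $q_0$ given by Lemma \ref{base}. Apply Lemma \ref{step} repeatedly, taking at order $q_n$
$$\delta_n=q_n^{-1}\exp\big(-(C+1)\,q_n\,\alpha(q_n)\big).$$
The hypothesis implies $\alpha(t)\to0$, so $\delta_n\ge e^{-q_n}$ if $q_0$ is large. If $q_0\ge\tau_k$, then $q_n\ge\tau_{k+n}$. Hence the sums $\sum\alpha(q_n)$ and $\sum(\log q_n)/q_n$ are as small as we wish when $q_0$ is large. By (a) the bound $\|DF_n\|_\infty\le e^\Gamma$ then persists, so by (b) each new pair is a stage and the induction continues. By (c), for $q_0$ large,
\begin{equation}\label{half}
E_n\ge1-\sum_i\Big(\frac{C+\log q_i}{q_i}+(C+1)\alpha(q_i)\Big)\ge\frac12\qquad\text{for all }n.
\end{equation}
By (a) the maps $F_n$ converge in $C^1$. They are uniformly bi-Lipschitz, so the limit $f$ is an area-preserving diffeomorphism.

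\medskip
\noindent\emph{Regularity.} Put $\rho_n=e^{-(C+1)q_n}$. Since $\alpha$ is nonincreasing, $\omega(\rho_n)\ge q_n\delta_n$. By (a), the values of $DF_{n+1}-DF_n$ at two points at distance $r$ differ by at most $\min\{2C\delta_n,\ e^{Cq_n}r\}$. For $r\ge\rho_n$ we have $2C\delta_n\le2C\omega(r)/q_n$. For $r\le\rho_n$ we have
$$e^{Cq_n}r=e^{-q_n}\frac r{\rho_n}\le\delta_n\frac{\omega(r)}{\omega(\rho_n)}\le\frac{\omega(r)}{q_n}.$$
As $\sum1/q_n<\infty$ and $F_0$ is smooth, $f$ is $C^{1+\alpha(\cdot)}$.

\medskip
\noindent\emph{Unique ergodicity and entropy.} By (a), $d_{C^0}(f,F_n)\le2e^{-3\Gamma q_n}$, and therefore
$$\max_{0\le t\le q_n}d_{C^0}(f^t,F_n^t)\le2q_ne^{-2\Gamma q_n}\longrightarrow0 .$$
By (d), the length $q_n$ Birkhoff averages under $f$ of any Lipschitz function converge uniformly to its integral. So area is the only invariant probability measure. It has full support, so $f$ is minimal. Moreover $F_n^{q_n}=\mathrm{id}$, so $f^{q_n}\to\mathrm{id}$ uniformly. A rigid measure-preserving map has zero entropy, and the variational principle gives $h_{\rm top}(f)=0$.

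\medskip
\noindent\emph{Exponents.} Fix $k\ge1$. An interval of times in $[0,q_n)$ is a union of blocks $[lk,(l+1)k)$ and of at most $2k$ further times. Since norms in $SL(2,\R)$ are at least $1$, the function $\Delta_n$ of the $n$-th stage $(a_n,H_n)$ satisfies
$$\Delta_n(z)\le2k\Gamma+\sum_{0\le l<\lfloor q_n/k\rfloor}\log\|DF_n^k(F_n^{lk}H_nz)\| .$$
Integrating and using \eqref{half}, we obtain
$$\frac12\le\frac{2k\Gamma}{q_n}+\frac1k\int\log\|DF_n^k\| .$$
Letting $n\to\infty$ gives $\frac1k\int\log\|Df^k\|\ge1/2$ for every $k$. By the subadditive ergodic theorem the top exponent $\lambda$ is at least $1/2$. The other exponent is $-\lambda$, because $\det Df=1$. \qed

\section{Proof of Theorem \ref{main}}

Suppose that the series diverges. Apply Theorem \ref{pos}, and let $z\in\Lambda_0$ correspond to a constant sequence of symbols. Then $z$ is a hyperbolic periodic point. Its exponents are those of the ergodic measure on its orbit, so they are within $\gamma$ of the exponents of $m$. This proves (a).

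Suppose that the series converges, and let $f$ be given by Theorem \ref{neg}. Being minimal, $f$ has no periodic point, and this proves (b) for $d=2$. For $d>2$, take a smooth diffeomorphism $g$ of the sphere $S^{d-2}$ with a hyperbolic fixed point $o$. The product $f\times g$ is $C^{1+\alpha(\cdot)}$ and has no periodic point. The product of area with the Dirac mass at $o$ is a hyperbolic ergodic measure for it. \qed

\begin{thebibliography}{99}
\itemsep -1pt

\bibitem{AK} D. V. Anosov, A. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem{ACW} A. Avila, S. Crovisier, A. Wilkinson, $C^1$ density of stable ergodicity, Adv. Math. 379 (2021), 107496.

\bibitem{AFLXZ} A. Avila, B. Fayad, P. Le Calvez, D. Xu, Z. Zhang, On mixing diffeomorphisms of the disk, arXiv:1509.06906.

\bibitem{B} J. Bochi, An isolated Lyapunov exponent, arXiv:2503.23054.

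\bibitem{BCS} C. Bonatti, S. Crovisier, K. Shinohara, The $C^{1+\alpha}$ hypothesis in Pesin theory revisited, J. Mod. Dyn. 7 (2013), 605--618.

\bibitem{BK} M. Brin, A. Katok, On local entropy, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983, 30--38.

\bibitem{CMZ} Y. Cao, Z. Mi, R. Zou, Stable manifolds, horseshoes and Lyapunov exponents for $C^1$ diffeomorphisms without domination, arXiv:2512.01269.

\bibitem{DGT} N. Ding, S. Gan, Y. Tong, SRB measures for $C^{1+\rm Dini}$ diffeomorphisms, arXiv:2607.13530.

\bibitem{G} K. Gelfert, Horseshoes for diffeomorphisms preserving hyperbolic measures, Math. Z. 283 (2016), 685--701.

\bibitem{H} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, Comment. Math. Helv. 58 (1983), 453--502.

\bibitem{Ka} B. Kalinin, Liv\v sic theorem for matrix cocycles, Ann. of Math. 173 (2011), 1025--1042.

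\bibitem{KS} B. Kalinin, V. Sadovskaya, Lyapunov exponents of cocycles over non-uniformly hyperbolic systems, arXiv:1707.05892.

\bibitem{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem{KM} A. Katok, L. Mendoza, Dynamical systems with nonuniformly hyperbolic behavior, supplement to A. Katok, B. Hasselblatt, Introduction to the Modern Theory of Dynamical Systems, Cambridge Univ. Press, 1995.

\bibitem{P} C. Pugh, The $C^{1+\alpha}$ hypothesis in Pesin theory, Publ. Math. IH\'ES 59 (1984), 143--161.

\bibitem{WZC} J. Wang, R. Zou, Y. Cao, The approximation of Lyapunov exponents by horseshoes for $C^1$-diffeomorphisms with dominated splitting, arXiv:1901.03013.

\bibitem{WS} Z. Wang, W. Sun, Lyapunov exponents of hyperbolic measures and hyperbolic periodic orbits, Trans. Amer. Math. Soc. 362 (2010), 4267--4282.

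\bibitem{ZS} Y. Zhou, W. Sun, The Lyapunov exponents of $C^1$ hyperbolic systems, Sci. China Math. 53 (2010), 1743--1752.

\end{thebibliography}
\end{document}
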